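# Gaps and spontaneous quantum anomalous Hall order in magic-angle graphene

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the flat-band interacting Hamiltonian of chiral magic-angle twisted bilayer graphene is an insulator in the thermodynamic limit: it has a volume-independent charge gap, with spin and valley included. On a torus of side $L$, its spectral gap is of order $L^{-2}$ with spin or valley, and is bounded below uniformly without them. In the latter case we prove that the gap survives small symmetric perturbations, and that $C_{2z}\mathcal T$ symmetry is spontaneously broken at low positive temperature. Hence the projected single-flavor interacting Bistritzer–MacDonald model has a spontaneous quantum anomalous Hall phase on an open set of parameters.

## 1. Introduction and results

### 1.1 Previous results

Ferromagnetic Slater determinants are exact ground states of the flat-band interacting (FBI) Hamiltonian [1–3]. Becker, Lin and Stubbs [4] made this rigorous. They also showed that adding or removing one electron on top of such a determinant costs positive energy [4, Prop. 5.3]. This does not exclude cheaper charged states, such as skyrmions.

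Stubbs, Ragone, MacDonald and Lin [5] determined the whole ground space at fixed finite size. They note that their argument breaks down in the thermodynamic limit, and they pose the gap above the ground space as an open problem.

Few-particle calculations [6] and numerics [7, 8] predict an insulator, with quantum anomalous Hall order in the single-flavor case. To my knowledge, no volume-independent many-body gap was proved for this model. Nor was its phase established away from the chiral flat limit or at positive temperature. The recent proofs of the Laughlin gap [9] concern a different Hamiltonian, a pseudopotential at fractional filling.

### 1.2 The model

In the conventions of [10], the chiral Hamiltonian on $L^2(\mathbb C;\mathbb C^4)$ is
$$\begin{pmatrix}0&D^*\\ D&0\end{pmatrix},\qquad D=\begin{pmatrix}2D_{\bar z}&\alpha \mathsf U(z)\\ \alpha \mathsf U(-z)&2D_{\bar z}\end{pmatrix},$$
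with moiré lattice $\Gamma\cong\mathbb Z^2$. As in [5], $\alpha$ is a real magic value with exactly two flat bands. The first magic angle has this property [11]. Put $\mathfrak h_+=\ker D\oplus0$ and $\mathfrak h_-=0\oplus\ker D^*$. We use four facts.

- **(F1)** $\mathfrak h_\pm$ are single Bloch bands, separated by a gap from the nonzero spectrum, with opposite Chern numbers of modulus one [10, Thms. 2, 4].
- **(F2)** Some Bloch function $\psi_0$ of $\mathfrak h_+$ vanishes only on $\Gamma$. Every Bloch function of $\mathfrak h_+$ is $\psi_0$ times a function holomorphic on $\mathbb C\setminus\Gamma$ ([10, Thm. 3] and the theta-function formula of [12]).
- **(F3)** The pointwise antiunitary $\mathcal K(u_1,u_2)=(\bar u_2,-\bar u_1)$ commutes with moiré translations and satisfies $\mathcal KD=-D^*\mathcal K$, by direct computation. So it identifies $\mathfrak h_+$ with $\mathfrak h_-$.
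- **(F4)** The antiunitary symmetry $\Theta=C_{2z}\mathcal T$ sends $z$ to $-z$ and exchanges $\mathfrak h_\pm$.

Since the Chern numbers cancel, $\mathfrak h=\mathfrak h_+\oplus\mathfrak h_-$ has an orthonormal basis of Schwartz Wannier functions $e_a$, where $a=(x,j)\in\mathbb Z^2\times\{1,2\}$. In this basis the projections $P_\pm$ onto $\mathfrak h_\pm$ are convolutions with rapidly decaying kernels.

Periodizing gives the model on $\Lambda=(\mathbb Z/L)^2$, with $N=L^2$ cells; we keep the same symbols. **Throughout, $L$ is even and sufficiently large, and constants $c,C>0$ do not depend on $L$.** Write $\langle a\rangle=\langle x\rangle=1+|x|_\infty$, using the torus distance, and let $\tau_x$ denote translation.

Electrons have $n$ flavors, with annihilation operators $\mathsf c_{a,i}$ on the Fock space over $\mathfrak h\otimes\mathbb C^n$. Let $N_\pm$ count the electrons in $\mathfrak h_\pm\otimes\mathbb C^n$, and let $\hat N=N_++N_-$. Fix an integer $0<\nu<2n$ and put
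$$J(A)=\sum_{a,b,i}A_{ab}\,\mathsf c^*_{a,i}\mathsf c_{b,i}-\frac\nu2\operatorname{Tr}A .$$
Let $\mathsf T_f$ be multiplication by $f$, compressed to $\mathfrak h$. The Hamiltonian is
$$H=\frac1{\text{area}}\sum_{\mathbf q}\hat V(\mathbf q)\,J(\mathsf T_{e^{i\mathbf q\cdot z}})\,J(\mathsf T_{e^{-i\mathbf q\cdot z}}),$$
where $\mathbf q$ runs over all momenta of the torus $\mathbb C/L\Gamma$. We assume that $\hat V(\mathbf q)=\hat V(-\mathbf q)>0$ and that $\hat V^{1/2}$ and all its derivatives are bounded. The gate-screened Coulomb potential $\tanh(d|\mathbf q|/2)/|\mathbf q|$ qualifies.

For $\nu=n=1,2,4$ these are exactly the three models of [5]. For $\nu\ne n$, $H$ differs from the FBI Hamiltonian by a one-body Hartree term and a constant.

Let $u$ have Fourier transform $\hat V^{1/2}$, and let $A_y$ be the periodization of $\mathsf T_{u(\cdot-y)}$. Its entries decay rapidly away from $y$, because convolution with $u$ preserves Schwartz functions. By Plancherel,
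$$H=\sum_{x\in\Lambda}h_x,\qquad h_x=\tau_xh_0=\int_{\text{cell }x}J(A_y)^2\,dy .$$

For $\lambda_++\lambda_-=\nu$, let $\Omega_\lambda$ be the Slater determinant filling the first $\lambda_\pm$ flavors of $\mathfrak h_\pm$. These states have zero energy. For $\nu=1$ there are two of them, the Chern insulators $\Omega_\pm$. Let $\Pi$ be the projection onto $\ker H$.

### 1.3 New results

**Theorem 1 (gaps).**

(a) For all $n$ and $\nu$, $\;H\ge c\,|\hat N-\nu N|$.

(b) If $n=1$, then $H\ge c\,(1-\Pi)$.

(c) If $n\ge2$, the least nonzero eigenvalue of $H$ lies between $cL^{-2}$ and $CL^{-2}$.

A *symmetric perturbation* is an operator $W=\sum_x\tau_xv$ commuting with $\Theta$, where $v$ is an even Hermitian polynomial of degree at most four in the $\mathsf c,\mathsf c^*$. Let $\|v\|_k$ be the sum of the moduli of its coefficients, each weighted by the largest $\langle a\rangle^k$ occurring in the monomial. For an arbitrary even Hermitian operator $w$, put
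$$|w|_k=\|w\|+\sum_{a,i}\langle a\rangle^k\|[w,\mathsf c_{a,i}]\|.$$

**Theorem 2 (stability).** Let $\nu=1$, $n\ge1$ and $r\ge3$. There are $k$ and $\epsilon_0>0$ with the following property. Let $W$ be a symmetric perturbation such that $v$ commutes with $\mathrm U(n)$ flavor rotations and $\epsilon=\|v\|_k\le\epsilon_0$. Then there are a number $E$ and a unitary $U$ with
$$(1-C\epsilon)H-L^{-r}\le U^*(H+W-E)U\le(1+C\epsilon)H+L^{-r},$$
and the middle operator commutes with $\Pi$. Moreover, $U$ is the time-one flow of a $\mathrm U(n)$-invariant generator $\sum_x\tau_xg(s)$ with $|g(s)|_r\le C\epsilon$.

In particular the charge gap persists. For $n=1$ there are two almost degenerate lowest levels below a uniform gap. They are spanned by $U\Omega_\pm$, which lie in the same quantum Hall phases as $\Omega_\pm$; see [13] for the invariance of the Hall conductance under locally generated unitaries. For $n\ge2$ the ground states remain saturated ferromagnets.

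**Theorem 3 (order at positive temperature).** Let $n=1$. There are $\theta_0>0$ and an integer $\ell$ with the following property. Let $W$ be a symmetric perturbation, let $T>0$, and suppose $\theta=\|v\|_3+T\le\theta_0$. If $\ell$ divides $L$ and $m\ge1/L$, then the Gibbs state of $H+W-m(N_+-N_-)$ at temperature $T$ satisfies
$$\frac{\langle N_+-N_-\rangle}{N}\ge1-C\sqrt\theta-C\,\frac{\log L}L .$$

The left side is odd in $m$. So it jumps at $m=0$ in the thermodynamic limit, and $\Theta$ is spontaneously broken.

**Corollary.** Consider the single-flavor Bistritzer–MacDonald model with interaction $\hat V$, projected to its two central bands, with the kinetic energy retained and densities measured from half filling. The conclusions of Theorems 2 and 3 hold on a neighborhood of the chiral magic point in the two parameters, twist angle and AA tunnelling.

*Proof.* Both parameters add smooth potentials that commute with $\Theta$ and with translations. By (F1) the two bands stay isolated, and their Bloch projection is smooth in the momentum and the parameters. Transport the $e_a$ by the canonical unitary between nearby projections, which commutes with $\Theta$. The new Wannier functions converge to the old ones in the Schwartz topology. In this basis the Hamiltonian is $H+W$ with $W$ symmetric, and $\|v\|_k\to0$ for every $k$, uniformly in $L$. ∎

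The constants are not explicit, and remote bands are projected out. Theorem 1 covers the eight-band model at charge neutrality; Theorems 2 and 3 do not.

## 2. The basic inequality

Call a matrix $A$ on $\mathfrak h$ *admissible* if it commutes with $P_\pm$ and $\operatorname{Tr}AP_+=\operatorname{Tr}AP_-$. By (F3), every $\mathsf T_f$ is admissible. Put
$$\|A\|_p=\sum_{a,b}|A_{ab}|\max(\langle a\rangle,\langle b\rangle)^p,\qquad \tilde h_x=\sum_y\langle x-y\rangle^{-6}h_y .$$

**Proposition 4.** For every admissible $A$,
$$\sum_x\tau_x\big(J(A)^*J(A)\big)\le C\|A\|_1^2\,H,\qquad J(A)^*J(A)\le C\|A\|_4^2\,\tilde h_0. \tag{1}$$

We will show that finitely many test matrices control all admissible ones. We then approximate the test matrices by densities and their commutators, and absorb the error.

Two families of rapidly decaying orbitals are needed. The first is the Parseval frame $\phi_a^\pm=P_\pm e_a$ of $\mathfrak h_\pm$.

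The second is an orthonormal family of translates $\chi_y^\pm\in\mathfrak h_\pm$, indexed by $y\in2\Lambda$. To construct it, take a smooth Bloch section $\xi(\mathbf k)$ whose zeros lie in one small disc, and divide it by
$$\Big(\tfrac14\sum_{\mathbf k'\in\{0,\pi\}^2}|\xi(\mathbf k+\mathbf k')|^2\Big)^{1/2}.$$
The resulting vector has orthonormal $2\mathbb Z^2$-translates. Periodization preserves this because $L$ is even.

**Lemma 5.** On the infinite lattice, the matrices $\mathsf T_f$ and $[\mathsf T_f,\mathsf T_g]$ with $\hat f,\hat g\in C_c^\infty$ span a dense subspace of the admissible matrices of finite $\|\cdot\|_p$ norm.

*Proof.* Let $\mathfrak B_\pm$ be the Banach algebra of matrices $A=P_\pm AP_\pm$ of finite norm. We first show, by Berezin's polarization argument, that the $P_+\mathsf T_f$ are dense in $\mathfrak B_+$.

A continuous functional has the form $A\mapsto\sum B_{ab}A_{ab}$ with $B$ polynomially bounded. If it annihilates every $P_+\mathsf T_f$, then $\sum B_{ab}\langle\phi^+_a(z),\phi^+_b(z)\rangle=0$ for all $z$. By (F2), $\phi_a^+=\Phi_a\psi_0$ with $\Phi_a$ holomorphic off $\Gamma$. The series
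$$\sum_{a,b} B_{ab}\overline{\Phi_a(z)}\,\Phi_b(z')$$
converges locally uniformly and vanishes for $z=z'$. Being antiholomorphic in $z$ and holomorphic in $z'$, it vanishes identically. Restoring the factors $\psi_0$ and integrating against two Wannier functions shows that the functional annihilates every $|\phi_{a}^+\rangle\langle\phi_{b}^+|$. So it vanishes on $\mathfrak B_+$, and Hahn–Banach gives density.

The map $A^t=\mathcal KA^*\mathcal K^{-1}$ is a bounded, trace-preserving bijection $\mathfrak B_+\to\mathfrak B_-$ that reverses products. It satisfies $(P_+\mathsf T_f)^t=P_-\mathsf T_f$. So the closed span contains $A+A^t$ for every $A\in\mathfrak B_+$. It also contains
$$[A+A^t,B+B^t]=[A,B]-[A,B]^t .$$
Hence it contains $[A,B]$ and $[A,B]^t$ separately. For a unit vector $\chi$,
$$\big[\,|\xi\rangle\langle\chi|,\;|\chi\rangle\langle\xi'|\,\big]=|\xi\rangle\langle\xi'|-\langle\xi',\xi\rangle|\chi\rangle\langle\chi| .$$
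So commutators span a dense subspace of the traceless part of $\mathfrak B_\pm$, and the lemma follows. ∎

*Proof of Proposition 4.* Fix a state $\rho$ and $\kappa\in\{0,3\}$. Put
$$\omega=\sum_x\langle x\rangle^{-2\kappa}\rho\circ\tau_x,\qquad q(A)=\omega\big(J(A)^*J(A)\big)^{1/2}.$$
We must show $q(A)\le C\|A\|_{1+\kappa}\,\omega(h_0)^{1/2}$. The seminorm $q$ satisfies
$$q(\tau_xA)\le\langle x\rangle^\kappa q(A),\qquad q([A,B])\le C\|A\|_{\rm tr}\,q(B)+C\|B\|_{\rm tr}\,q(A),\tag{2}$$
$$q(e^{iB}Ae^{-iB})\le q(A)+C\|A\|_{\rm tr}\,q(B)\qquad(B=B^*).\tag{3}$$
These follow from $\langle x+y\rangle\le\langle x\rangle\langle y\rangle$, $J([A,B])=[J(A),J(B)]$, $\|J(A)\|\le C\|A\|_{\rm tr}$ and $|e^{it}-1|\le|t|$.

*Step 1: test matrices.* For a unit vector $\chi$, write $\xi^\perp=\xi-\langle\chi,\xi\rangle\chi$ and define the seminorm
$$q_\chi(\xi)=q(|\xi^\perp\rangle\langle\chi|)+q(|\chi\rangle\langle\xi^\perp|).$$
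If $\|\xi\|,\|\xi'\|\le1$, then
$$q\big(|\xi\rangle\langle\xi'|-\langle\xi',\xi\rangle|\chi\rangle\langle\chi|\big)\le Cq_\chi(\xi)+Cq_\chi(\xi').\tag{4}$$
Indeed, this matrix is the commutator of $|\xi^\perp\rangle\langle\chi|$ and $|\chi\rangle\langle\xi'^\perp|$, plus bounded multiples of those two matrices.

The test matrices are:

- $G_0=|\chi_0^+\rangle\langle\chi_0^+|+|\chi_0^-\rangle\langle\chi_0^-|$;
- for each sign, $|\xi^\perp\rangle\langle\chi_0^\pm|$ and its adjoint, where $\xi=\chi_y^\pm$ with $y$ a neighbor of $0$ in $2\Lambda$, or $\xi=\phi_a^\pm$ with $a$ in the supercell $\{0,1\}^2$.

They are admissible, and their number does not depend on $L$. Let $M$ be the maximum of $q$ on them.

*Step 2: they control every admissible matrix.* Fix a sign and drop it from the notation. Let $0,y_1,\dots,y_J=y$ be a shortest path in $2\Lambda$. Conjugate $|\chi_{y_1}\rangle\langle\chi_0|$ successively by the plane rotations taking $\chi_{y_j}$ to $\chi_{y_{j+1}}$. Their generators are combinations of translated test matrices, so (2) and (3) give
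$$q_{\chi_y}(\chi_0)\le C\langle y\rangle^{1+\kappa}M .$$
If $a$ lies in the supercell at $y$, then $q_{\chi_y}(\phi_a)\le2\langle y\rangle^\kappa M$ by (2). Apply (4) with $\chi=\chi_y$ to the pair $\phi_a-\langle\chi_0,\phi_a\rangle\chi_0$ and $\chi_0$, in both orders. This gives
$$q_{\chi_0}(\phi_a)\le C\langle a\rangle^{1+\kappa}M .$$
Every admissible $A$ can be written as
$$A=\operatorname{Tr}(AP_+)\,G_0+\sum_{\pm}\sum_{a,b}A_{ab}\Big(|\phi_a^\pm\rangle\langle\phi_b^\pm|-\langle\phi_b^\pm,\phi_a^\pm\rangle|\chi_0^\pm\rangle\langle\chi_0^\pm|\Big).$$
Using (4) again, we obtain a constant $C_0$, independent of $L$ and $\rho$, with
$$q(A)\le C_0\|A\|_{1+\kappa}M.\tag{5}$$

*Step 3: absorption.* If $\hat f\in C_c^\infty$, then $f=u*g$ with $g$ Schwartz. So the periodized $\mathsf T_f$ equals $\int g(y)A_y\,dy$, and Cauchy–Schwarz gives $q(\mathsf T_f)\le C_f\,\omega(h_0)^{1/2}$. By (2), the same kind of bound holds for $[\mathsf T_f,\mathsf T_{f'}]$.

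By Lemma 5, the infinite-lattice version of each test matrix $G$ lies within $1/(4C_0)$ of a fixed finite combination of such matrices, in the norm $\|\cdot\|_{1+\kappa}$. Let $G'$ be the same combination formed on the torus. It is admissible. Periodization contracts $\|\cdot\|_p$, and it respects products and inner products of fixed rapidly decaying objects up to errors that vanish as $L\to\infty$. Hence $\|G-G'\|_{1+\kappa}\le1/(2C_0)$ for large $L$. By (5),
$$q(G)\le M/2+C\omega(h_0)^{1/2}.$$
Maximizing over $G$ gives $M\le C\omega(h_0)^{1/2}$, and (5) finishes the proof. ∎

## 3. Domination of local operators

Let $F=F_+\oplus F_-$, where $F_\pm\subset\mathfrak h_\pm$ has dimension $d_\pm\ge1$. Let $\Pi_F$ project onto the joint kernel of the $J(A)$ with $A$ admissible and supported in $F$. Proposition 4 gives $\Pi_{\mathfrak h}=\Pi$.

With matrix units $E_{ij}$ of $F_\pm$, define the Casimir operators
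$$\mathcal C_\pm=\sum_{i,j}\big|J(E_{ij}-\delta_{ij}1_{F_\pm}/d_\pm)\big|^2,\qquad |X|^2=X^*X .$$
On a nontrivial irreducible representation of $\mathfrak{sl}(d)$, the Casimir is at least $d-1/d\ge d/2$.

By skew Howe duality [14], the $\mathfrak{sl}(F_+)$-invariant vectors in the Fock space over $F_+\otimes\mathbb C^n$ form one irreducible $\mathrm U(n)$-representation for each $\lambda_+\in\{0,\dots,n\}$. It is generated by the determinant filling $F_+\otimes\mathbb C^{\lambda_+}$, and by Weyl's formula its dimension is at most $(d_++1)^{n^2/4}$. The same holds for $F_-$.

The operator $Z_F=J(1_{F_+}/d_++1_{F_-}/d_-)$ commutes with $\mathcal C_\pm$. On invariant vectors it takes the integer values $\lambda_++\lambda_--\nu$. Therefore
$$1-\Pi_F\le\frac2{d_+}\mathcal C_++\frac2{d_-}\mathcal C_-+Z_F^2.\tag{6}$$
Taking $F=\mathfrak h$ also recovers the theorem of [5]: $\ker H$ is spanned by the $\mathrm U(n)\times\mathrm U(n)$-orbits of the $\Omega_\lambda$.

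We use a standard approximation. Let $w$ be even and Hermitian, and let $F\subset\mathfrak h$ be any subspace. Average $w$ over conjugation by the Majorana operators of an orthonormal basis $\{\xi\}$ of $F^\perp\otimes\mathbb C^n$. The result $w_F$ is an even operator on the modes of $F\otimes\mathbb C^n$, and
$$\|w-w_F\|\le2\sum_\xi\|[w,\mathsf c(\xi)]\|.\tag{7}$$

**Proposition 6.** Let $p=20+n^2$. There is an operator $K\ge0$ with $\sum_x\tau_xK\le CH$ such that
$$\pm w\le|w|_p\,K$$
for every even Hermitian $w$ with $w\Pi=0$.

*Proof.* Diagonalize $P_\pm\langle x\rangle^{2p}P_\pm$ on $\mathfrak h_\pm$, with unit eigenvectors $\xi$ and eigenvalues $R_\xi^{2p}$. Let $F=F(R)$ be the span of those with $R_\xi\le R$. Both $F_\pm$ are nonzero once $R\ge R_0$, a constant.

Each such $\xi$ has at least half its mass in $\{\langle x\rangle\le2R\}$, so $\dim F\le CR^2$ by Bessel's inequality. Also $\sum_a\langle a\rangle|\xi(a)|\le C\|\langle x\rangle^3\xi\|\le CR^3$. Thus (6) involves $O(R^4)$ matrices, each with $\|\cdot\|_1\le CR^6$, and (1) gives
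$$\sum_x\tau_x(1-\Pi_F)\le CR^{16}H.\tag{8}$$

Every eigenvector satisfies $|\xi(a)|=|\langle\xi,\phi_a^\pm\rangle|\le R_\xi^{-p}\|\langle x\rangle^p\phi_a^\pm\|\le C(\langle a\rangle/R_\xi)^p$. With (7) and the dimension bound, this gives
$$\|w-w_F\|\le CR^{2-p}|w|_p .$$
Each $\mathrm U(n)^2$-rotation of a determinant generating $\operatorname{ran}\Pi_F$ is a tensor factor of a ground state of $H$. So $w_F$ maps it to a vector of norm at most $\|w-w_F\|$. By Schur orthogonality, $\Pi_F$ is an integral of the projections onto these vectors, with total weight at most $CR^{n^2}$. Hence
$$\|w\Pi_F\|\le CR^{-18}|w|_p .$$

Let $\Pi_j=\Pi_{F(2^jR_0)}$ for $j\ge0$, and $\Pi_{-1}=1$. These projections decrease to $\Pi$. With $Q_j=\Pi_{j-1}-\Pi_j$ we have $w=\sum_{i,j}Q_iwQ_j$ and $\|Q_iwQ_j\|\le C2^{-9(i+j)}|w|_p$. By Cauchy–Schwarz,
$$\pm w\le |w|_p\,K,\qquad K=C\sum_{j\ge0}2^{-17j}(1-\Pi_j).$$
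By (8), $\sum_x\tau_xK\le CH$. ∎

## 4. Proof of Theorem 1

Let $p_a^\pm=\|\phi_a^\pm\|^2$. For each sign, these numbers sum to $1$ over the two orbitals of a cell. They are bounded below, since otherwise $P_\pm(\mathbf k)$ would be constant, contrary to (F1). Let $\pi_a^\pm$ count the electrons in the orbital $\phi_a^\pm/\|\phi_a^\pm\|$. Then $N_\pm=\sum_ap_a^\pm\pi_a^\pm$.

**(a)** Let $a,b$ run over the orbitals of the cell $x$. We have
$$\hat N-\nu N=\sum_x\sum_{a,b}p_a^+p_b^-\,(\pi_a^++\pi_b^--\nu).$$
Each bracket has integer spectrum, so its absolute value is at most its square. It also equals $\tau_xJ(A)$ for an admissible $A$ with $\|A\|_1\le C$. By (1), $\pm(\hat N-\nu N)\le CH$. Since $\hat N$ commutes with $H$, (a) follows.

**(b)** Now $\pi_a=\pi_a^+$ is a projection, and $(\pi_a-\pi_b)\Pi=0$. Apply Proposition 6 to each step of a shortest path from $a$ to $b$. This gives $\pi_a-\pi_b\le CH$ for all $a,b$. Averaging over $b$,
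$$\pi_a-N_+/N\le CH.\tag{9}$$

Let $\psi$ be a unit joint eigenvector of $H,N_+,N_-$ with energy $E>0$. By (a) we may assume $N_++N_-=N$. Using $\Theta$, we may assume that $N_+$ has eigenvalue $j\le N/2$. Also $j\ge1$, since $j=0$ gives $\Omega_-$. Evaluating (9) on $\pi_a\psi$ gives
$$\tfrac12\|\pi_a\psi\|^2\le C\langle\pi_a\psi,H\pi_a\psi\rangle=CE\|\pi_a\psi\|^2+C\langle\psi,w_a\psi\rangle,$$
where $w_a=-\frac12[\pi_a,[\pi_a,H]]$.

The operator $w_a$ annihilates $\Omega_\pm$, and its translate to the origin has bounded $|\cdot|_p$ norm. So $\sum_ap_a^+w_a\le CH$ by Proposition 6. Summing the last display with weights $p_a^+$ yields $j/2\le CE(j+1)$. Hence $E\ge c$.

**(c)** Take $F=\mathfrak h$ in (6). Since the $\phi_a^\pm$ form a Parseval frame,
$$\mathcal C_\pm=\sum_{a,b}\big|J\big(|\phi_a^\pm\rangle\langle\phi_b^\pm|-\langle\phi_b^\pm,\phi_a^\pm\rangle P_\pm/N\big)\big|^2 .$$
There are $4N^2$ matrices here, each with $\|\cdot\|_1\le CL$. As $\mathcal C_\pm$ is translation invariant, (1) gives $N\mathcal C_\pm\le CN^2L^2H$. Likewise $NZ_{\mathfrak h}^2\le CL^2H$. So $1-\Pi\le CL^2H$.

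For the upper bound choose $\lambda$ with $0<\lambda_+<n$. For $B=P_+BP_+$, put $\psi_B=\sum B_{ab}\mathsf c^*_{a,n}\mathsf c_{b,1}\Omega_\lambda$. Then $\|\psi_B\|=\|B\|_{\rm HS}$, and $J(A)\psi_B=\psi_{[A,B]}$ for admissible $A$. A traceless $B$ is a sum of commutators of traceless matrices on $\mathfrak h_+$, so in that case $\psi_B\perp\ker H$.

The matrix $B=P_+e^{2\pi ix_1/L}P_+$ is traceless. It satisfies $\|B\|_{\rm HS}^2\ge N/2$ and $\|[A_y,B]\|_{\rm HS}\le C/L$. So the Rayleigh quotient of $\psi_B$ is at most $CL^{-2}$. ∎

## 5. Proof of Theorem 2

We follow the spectral-flow strategy of [15], with Proposition 6 supplying the relative bound. The locality estimates we need are standard.

**Lemma 7.** For every $k$ there is $k'$ such that, for even Hermitian $g$ and $X$,
$$\Big|\,i\Big[\sum_x\tau_xg,\,X\Big]\Big|_k\le C|g|_{k'}|X|_{k'} .$$
If $|g(t)|_{k'}$ is bounded, the Heisenberg evolution generated by $\sum_x\tau_xg(t)$ satisfies $|X(t)|_k\le C(1+|t|)^{k'}|X|_{k'}$, with $C$ depending on that bound.

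*Proof.* By (7), $X$ is a sum over $R\ge1$ of terms supported in the ball of radius $R$ and of norm $O(R^{-k'}|X|_{k'})$. The same holds for $g$. Counting overlapping pairs gives the first bound.

For the second, let $R=\langle a\rangle\ge C(1+|t|)^4$, and truncate $g$ and $X$ at radius $\sqrt R$. The Lieb–Robinson bound for truncated interactions [16, §3] bounds the commutator of the evolved truncation with $\mathsf c_{b,i}$ by $C\|X\|e^{C|t|-c|b|/\sqrt R}$. By Duhamel's formula and this bound, the truncations change $X(t)$ by at most $CR^{3-k'/2}|X|_{k'}$. So $\|[X(t),\mathsf c_{a,i}]\|$ obeys the same estimate. Use the trivial bound for the remaining $a$, and take $k'=4k+14$. ∎

Let $H_s=H+sW$. The subspace $\mathcal V$ in which only flavor 1 is occupied is invariant, and on it $H$ is the Hamiltonian with $n=1$. Let $\gamma$ be the constant of Theorem 1(b). Suppose that for $0\le s\le s_*$ the two lowest eigenvalues of $H_s|_{\mathcal V}$ are separated from the others by at least $\gamma/2$.

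By the spectral-flow theorem [17], there is a real, odd, rapidly decaying function $f_1$, depending only on $\gamma$, with the following property. The solution of
$$U_s'=iG_sU_s,\qquad U_0=1,\qquad G_s=\int f_1(t)\,e^{itH_s}We^{-itH_s}\,dt,$$
carries $\operatorname{span}\{\Omega_\pm\}$ to the span of the two lowest eigenvectors of $H_s|_{\mathcal V}$.

We use this formula on the whole Fock space. The unitary $U_s$ commutes with translations and with $\mathrm U(n)$. It commutes with $\Theta$ because $f_1$ is real and odd.

Fix $k_1=p+r+2$, with $p$ as in Proposition 6. Take $k$ large enough for the finitely many applications of Lemma 7 below. That lemma gives the stated bound on the generator. It also gives
$$\tilde H:=U_{s_*}^*H_{s_*}U_{s_*}=\sum_x\tau_x(h_0+y),$$
with $y=O(\epsilon)$ in as high a norm as we need.

Let $f_0$ be a real Schwartz function with integral $1$ and Fourier support in $(-\gamma/2,\gamma/2)$. Put
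$$w=\int f_0(t)\Big(e^{it\tilde H}(h_0+y)e^{-it\tilde H}-e^{itH}h_0e^{-itH}\Big)dt .$$
Then $\tilde H=H+\sum_x\tau_xw$. Duhamel's formula and Lemma 7 give $|w|_{k_1}\le C\epsilon$.

On $\mathcal V$, the space $\operatorname{span}\{\Omega_\pm\}$ is a spectral subspace of both $H$ and $\tilde H$, isolated by $\gamma/2$. The support condition on $\hat f_0$ implies that $w$ preserves it. We now examine this $2\times2$ block.

- The diagonal entries are $\langle\Omega_\pm,\tilde H\Omega_\pm\rangle/N$, by translation invariance. By $\Theta$ symmetry they have a common value $e$, with $|e|\le C\epsilon$.
- The off-diagonal entry is $\langle\Omega_+,[\pi,w]\Omega_-\rangle$, where $\pi$ is the occupation of an orbital $\chi_x^+$ with $|x|\ge L/4$. It is therefore $O(\epsilon L^{-k_1})$.

The space $\ker H$ is the sum of two irreducible $\mathrm U(n)$-representations, with highest weight vectors $\Omega_\pm$. Since $w$ is $\mathrm U(n)$-invariant, it commutes with $\Pi$, and $o=(w-e)\Pi$ has norm $O(\epsilon L^{-k_1})$. Hence $|o|_p\le CL^{p+2}\|o\|\le C\epsilon$. Proposition 6, applied to $w-e-o$, gives
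$$\pm(\tilde H-Ne-H)\le C\epsilon H+C\epsilon L^{2-k_1}.$$

For small $\epsilon_0$, the min–max principle now shows that the separation at $s_*$ is at least $3\gamma/4$. By continuity we may take $s_*=1$, and the last display is the theorem. ∎

## 6. Proof of Theorem 3

The quantum Peierls arguments of [18] start from a classical or commuting Hamiltonian. Local commuting-projector Hamiltonians have zero Hall conductance [19], so they cannot describe our phases. Moreover, $\Theta$ is antiunitary and moves points, so it cannot be applied to the inside of a contour.

Instead, we bound the free energy of each domain by gluing it into a Gibbs state of its own phase. We then locate the domain walls by a measurement that costs much less energy than the walls do. Throughout, $n=\nu=1$ and all states are even.

### 6.1 Defects and classical spins

Summing over the two orbitals of the cell $x$, define
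$$d_x^\pm=\sum_{a}\big[p_a^\pm(1-\pi_a^\pm)+p_a^\mp\pi_a^\mp\big]\ge0,\qquad\tilde d_z^\pm=\sum_x\langle x-z\rangle^{-11}d_x^\pm .$$
These count particles and holes relative to $\Omega_\pm$. They satisfy $d_x^++d_x^-=2$ and $\sum_xd_x^\pm=N\mp(N_+-N_-)$.

For $A\subset\Lambda$, let $S_A(\rho)$ be the entropy of the restriction of $\rho$ to $A$, and put
$$\mathcal F_A^\pm(\rho)=\sum_{x\in A}\rho(h_x+\tau_xv+md_x^\pm)-TS_A(\rho).$$
The minimizers $\varrho^\pm$ of $\mathcal F_\Lambda^\pm$ are translation-invariant Gibbs states, exchanged by $\Theta$. They have the same free energy $\mathcal F_*\le\theta N$ and the same defect density $\delta(m)=\varrho^\pm(d_0^\pm)$. Our task is to bound $\delta(m)$. For every state $\rho$,
$$\rho(H)+m\sum_x\rho(d_x^+)\le\mathcal F_\Lambda^+(\rho)-\mathcal F_*+C\theta N.\tag{10}$$

For $z$ in the supercell at $y\in2\Lambda$, let $\sigma_z=1$ if $\chi_y^+$ is occupied and $\sigma_z=-1$ otherwise. These operators commute. For neighbors $z,z'$ and any $A\subset\Lambda$,
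$$(\sigma_z-\sigma_{z'})^2\le C\tilde h_z,\qquad\tilde d_z^\pm\le C(1\mp\sigma_z)+C\tilde h_z,\tag{11}$$
$$\pm\sum_{x\in A}(d_x^+-1+\sigma_x)\le CH.\tag{12}$$

The first bound in (11) is a case of (1). For the second, put $\pi=(1+\sigma_z)/2$. Since $1-\pi_a^+$ is a projection, (1) gives, for $a$ in the cell $x$,
$$1-\pi_a^+\le2(1-\pi)+2(\pi-\pi_a^+)^2\le1-\sigma_z+C\langle x-z\rangle^8\tilde h_z .$$
The other terms of $d_x^\pm$ are handled in the same way, using $\pi+\pi_a^--1$ for the opposite band. Finally, (12) follows from Proposition 6.

### 6.2 Gluing

Let $\partial A$ be the set of sites of $A$ at distance one from $A^c$.

**Lemma 8.** For states $\rho,\rho'$ and $A\subset\Lambda$, there is a state $\omega$ with the following properties.

(i) $S_\Lambda(\omega)\ge S_A(\rho)+S_{A^c}(\rho')-C|\partial A|$.

(ii) For every even polynomial $g$ of degree at most four,
$$\Big|\sum_x\omega(\tau_xg)-\sum_{x\in A}\rho(\tau_xg)-\sum_{x\notin A}\rho'(\tau_xg)\Big|\le C\|g\|_3\,|\partial A| .$$

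(iii) For $g=h_0$, the left side of (ii) is also at most $C\sum_{z\in\partial A}(\rho+\rho')(\tilde d_z^\pm)$, for either sign.

*Proof.* We use Fock-space localization [20], with a cutoff that commutes with $P_\pm$. Let $X=P_+1_AP_++P_-1_AP_-$, and define isometries $\mathfrak h\to\mathfrak h\oplus\mathfrak h$ by
$$I=\big(\sin\tfrac\pi2X,\ \cos\tfrac\pi2X\big),\qquad I_0=(1_A,\ 1_{A^c}).$$
Let $\omega$ be the pullback of $\rho\otimes\rho'$ under $\mathsf c(\xi)\mapsto\mathsf c(I\xi)$.

We have $X-1_A=-P_+[1_A,P_-]-P_-[1_A,P_+]$. Duhamel's formula therefore gives, for every $k$ and uniformly in $A$,
$$|(I-I_0)_{ab}|\le C_k\langle a-b\rangle^{-k}\big(1+\operatorname{dist}(b,\partial A)\big)^{-k}.\tag{13}$$

(i) The restrictions of $\rho\otimes\rho'$ to $\operatorname{ran}I$ and $\operatorname{ran}I_0$ have entropies $S_\Lambda(\omega)$ and $S_A(\rho)+S_{A^c}(\rho')$. Let $\vartheta_j$ be the principal angles between these subspaces. Their sines are the singular values of $(1-I_0I_0^*)(I-I_0)$. Subadditivity of $\operatorname{Tr}|\cdot|^{1/2}$ (the McCarthy–Rotfel'd inequality) and (13) give
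$$\sum_j\sqrt{\vartheta_j}\le C\sum_{a,b}|(I-I_0)_{ab}|^{1/2}\le C|\partial A| .$$
Pass from one subspace to the other by rotating one principal vector at a time. Each rotation changes the state by $O(\vartheta_j)$ in trace norm and fixes its restriction to the other modes. By the Alicki–Fannes inequality [21], the conditional entropy of the rotated mode changes by $O(\vartheta_j\log(e/\vartheta_j))=O(\sqrt{\vartheta_j})$. This proves (i).

(ii) Let $I_x=(1,0)$ for $x\in A$ and $I_x=(0,1)$ otherwise, and put $R_x=1+\operatorname{dist}(x,\partial A)$. By (13), $\|(I-I_x)e_a\|\le C\langle a-x\rangle^3R_x^{-3}$. Replace $I$ by $I_x$ in each monomial of $\tau_xg$, and use $\sum_xR_x^{-3}\le C|\partial A|$.

(iii) Take the sign $+$; the other is identical. For $B$ on the doubled space commuting with $P_\pm$,
$$J_+(B):=\sum_{a,b}B_{ab}\mathsf c_a^*\mathsf c_b-\operatorname{Tr}BP_+=\sum_{a,b}B_{ab}\big[\mathsf c^*(\phi_a^-)\mathsf c(\phi_b^-)-\mathsf c(\phi_b^+)\mathsf c^*(\phi_a^+)\big].$$
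Our embedding sends $J(A_y)$ to $J_+(IA_yI^*)$. In each term on the right, the rightmost factor $Y$ satisfies $Y^*Y\le d^+_{x'}$, where $x'$ is its cell.

Use the seminorm $(\rho\otimes\rho')(Y^*Y)^{1/2}$. Let $y$ lie in the cell $x$, and put $\beta_x=(\rho+\rho')(\tilde d_x^+)^{1/2}$. Both $J_+(IA_yI^*)$ and $J_+(I_xA_yI_x^*)$ have seminorm at most $C\beta_x$. By (13), their difference has seminorm at most $CR_x^{-14}\beta_x$. So the error from $h_x$ is at most $CR_x^{-14}\beta_x^2$. Now use $\tilde d^+_x\le R_x^{11}\tilde d^+_z$ for a nearest $z\in\partial A$, and sum over $x$. ∎

Let $\eta>0$ be small and let $\ell\ge\eta^{-2}$ be even. Until they are fixed, constants are independent of both. Assume for now that
$$\theta\le\ell^{-2},\qquad 1/L\le m\le\ell^{-2},\qquad\delta(m)\le\eta.\tag{14}$$

A translation-invariant state satisfies $S_B\ge|B|S_\Lambda/N$ for every $B\subset\Lambda$ (Shearer's inequality). To see this, order the sites. Strong subadditivity, which holds for fermions [22], gives $S_B\ge\sum_{x\in B}S(x\mid\text{all earlier sites})$. Now average over translates of $B$.

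Hence $\mathcal F^\pm_{A^c}(\varrho^\pm)\le|A^c|\mathcal F_*/N$. Apply Lemma 8 with $\rho'=\varrho^\pm$, and use $\mathcal F^\pm_\Lambda(\omega)\ge\mathcal F_*$. For every $\rho$ and $A$ we obtain
$$\mathcal F_A^\pm(\rho)\ge\frac{|A|}N\mathcal F_*-C\sum_{z\in\partial A}\big(\rho(\tilde d_z^\pm)+\eta\big).\tag{15}$$

### 6.3 The cost of prescribed walls

Tile $\Lambda$ by $\ell\times\ell$ blocks. Two blocks are *adjacent* if they touch, possibly at a corner. Let $\bar\sigma_b$ be the average of $\sigma$ over the $3\times3$ square of blocks centered at $b$.

A *labeling* $s$ assigns $s_b\in\{+1,0,-1\}$ to each block, so that no adjacent blocks have opposite signs. Sites inherit the label of their block. Let $|s|$ be the number of zero blocks, and let $\partial s$ be the set of nonzero blocks adjacent to a zero block. With $\varphi(t)=(1-(1-|t|)/\eta)_+$, define the mismatch
$$\Delta_s(\sigma)=\sum_{b:\,s_b=0}\varphi(\bar\sigma_b)+\sum_{b\in\partial s}(1-s_b\bar\sigma_b)+\frac m\ell\sum_x(1-s_x\sigma_x).$$

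**Lemma 9.** Assume (14), with $\eta$ small. For every labeling $s$ and state $\rho$,
$$\mathcal F_\Lambda^+(\rho)-\mathcal F_*\ge c\sqrt\eta\,\ell|s|+\rho\Big(m\sum_x(1-\sigma_x)-C\ell\Delta_s-CmH\Big).$$

*Proof.* Let $r(x)$ be the distance from $x$ to the zero blocks, and put $\zeta_x=\min\{1,(2-r(x)/\ell)_+\}$. Choose a random integer $t\in[\ell,2\ell)$ with $\mathbb P(t\ge j)=(2-j/\ell)^2$ for $\ell\le j\le2\ell$. Set
$$A_0=\{r\le t\},\qquad A_\pm=\{r>t,\ s_x=\pm1\}.$$
Then $\mathbb P(x\in A_0)=\zeta_x^2$. The probability $b_z$ that $z\in\partial A_+\cup\partial A_-$ vanishes unless $\ell<r(z)\le2\ell$, and
$$b_z\le2\zeta_z/\ell+\ell^{-2}\le3/\ell .$$
At most $25\ell^2|s|$ sites have $r\le2\ell$.

Use $S_\Lambda\le S_{A_+}+S_{A_-}+|A_0|\log4$, apply (15) to $A_\pm$ with the matching sign, and average over $t$. The errors $C\theta|A_0|$ are $O(|s|)$. This gives
$$\mathcal F_\Lambda^+(\rho)-\mathcal F_*\ge\rho\Big(\sum_x\zeta_x^2h_x-C\sum_zb_z\tilde d_z^{\,s_z}+mY\Big)-C\eta\ell|s|,\tag{16}$$
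where $Y$ is the average over $t$ of $\sum_\Lambda d_x^+-\sum_{A_+}d_x^+-\sum_{A_-}d_x^-$. By (12),
$$mY\ge m\sum_x(1-\sigma_x)-\ell\Delta_s-CmH .$$

We bound the cost of the cut using (11). Each $z$ with $b_z>0$ lies in the averaging square of a block of $\partial s$ with the same sign. Therefore
$$\sum_zb_z(1-s_z\sigma_z)\le C\ell\Delta_s .$$
Since $\zeta$ is $1/\ell$-Lipschitz and $\|h_x\|\le C$,
$$C\sum_zb_z\tilde h_z\le\frac{C'}\ell\sum_x\zeta_xh_x+C'|s|\le\frac12\sum_x\zeta_x^2h_x+C''|s| .$$

It remains to bound the gain. The Lipschitz property also gives
$$\sum_{r(x)\le\ell}\tilde h_x\le C\sum_x\zeta_x^2h_x+C|s| .$$
The isoperimetric inequality in a square shows that the averaging square of $b$ contains at least $c\ell\sqrt{1-|\bar\sigma_b|}\ge c\ell\sqrt\eta\,(1-\varphi(\bar\sigma_b))$ neighboring pairs with different spins. Sum over the zero blocks and use (11):
$$\sum_x\zeta_x^2h_x\ge c\ell\sqrt\eta\,(|s|-\Delta_s)-C|s| .$$
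Insert these bounds in (16). For small $\eta$, the term $c\sqrt\eta\,\ell|s|$ absorbs $C(\eta\ell+1)|s|$. ∎

### 6.4 Measuring the walls

A *cluster* of a labeling is a connected component of its zero blocks. Let $\mathcal S_R$ be the set of labelings in which every cluster has at least $R$ blocks.

There are at most $NC^j$ connected sets of $j$ blocks, and a zero set admits at most $2^{1+8|s|}$ choices of signs. So for a large absolute constant $\mu$,
$$\log\sum_{s\in\mathcal S_R}e^{-\mu|s|}\le\Xi:=1+Ne^{-R}.$$
Consequently, every probability law on $\mathcal S_R$ satisfies
$$\text{Shannon entropy}\le\mu\,\mathbb E|s|+\Xi.\tag{17}$$

Measure $\varrho=\varrho^+$ with the operators $M_s=p(s|\sigma)^{1/2}$, where
$$p(s|\sigma)=Z(\sigma)^{-1}\exp\big(9|s|-\Delta_s(\sigma)/\eta\big),\qquad s\in\mathcal S_R,$$
and $Z$ normalizes the law. The outcome $s$ has probability $p_s$ and leaves the state $\rho_s=M_s\varrho M_s/p_s$. From now on, $\mathbb E$ refers to drawing $\sigma$ from $\varrho$ and then $s$ from $p(\cdot|\sigma)$.

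**Lemma 10.** $\ \sum_sp_s\mathcal F_\Lambda^+(\rho_s)-\mathcal F_*\le C\big(\mathbb E|s|+m^2N+\Xi\big)$.

*Proof.* The channel $\rho\mapsto\sum_sM_s\rho M_s$ is unital, so it does not decrease entropy. With (17), this gives $S_\Lambda(\varrho)\le\sum_sp_sS_\Lambda(\rho_s)+\mu\mathbb E|s|+\Xi$.

For the energy, expand each $e_a$ in the $\chi_y^+$ and a remainder orthogonal to all of them. This writes $H+W+m\sum_xd_x^+=\sum_Yg_Y$, where $Y\subset2\Lambda$ has at most four elements. Each $g_Y$ is Hermitian and commutes with the spins outside $Y$, and $\sum_{Y\ni y}\|g_Y\|\le C$.

Say that $s$ is *near* $Y$ if it has a zero block within distance $2\ell$ of $Y$. Changing the spins in $Y$ changes $\Delta_s/\eta$ by at most
$$C\eta^{-2}\ell^{-2}\,\mathbf 1[s\text{ near }Y]+Cm\le1 .$$
So if $\sigma$ and $\sigma'$ agree outside $Y$, then
$$\sum_s\big(M_s(\sigma)-M_s(\sigma')\big)^2\le\kappa_Y(\sigma):=C\eta^{-4}\ell^{-4}\,p(s\text{ near }Y\,|\,\sigma)+Cm^2,$$
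and $\kappa_Y(\sigma')\le C\kappa_Y(\sigma)$.

Now use the localization identity
$$\sum_sM_sg_YM_s-g_Y=-\tfrac12\sum_s[M_s,[M_s,g_Y]] .$$
On a joint eigenspace of the spins outside $Y$, we may subtract from $M_s$ its value at one configuration without changing the commutators. So the right side is at most $C\|g_Y\|\kappa_Y(\sigma)$. Summing over nonempty $Y$, the energy increases by at most $C\eta^{-4}\ell^{-2}\,\mathbb E|s|+Cm^2N$. Since $\ell\ge\eta^{-2}$, the lemma follows. ∎

Apply Lemma 9 to each pair $(s,\rho_s)$ and average. Lemma 10 and (10) give, for small $\eta$,
$$c\sqrt\eta\,\ell\,\mathbb E|s|+m\,\mathbb E\sum_x(1-\sigma_x)\le C\ell\,\mathbb E\Delta_s+C(\Xi+m^2N+m\theta N).\tag{18}$$
Applying (17) to the law $p(\cdot|\sigma)$ gives
$$\mathbb E\Delta_s\le\eta\big[(\mu+9)\,\mathbb E|s|+\Xi-\mathbb E\log Z\big].\tag{19}$$

We bound $Z$ from below by exhibiting one labeling. Let $s^1_b$ be the sign of $\bar\sigma_b$ if $|\bar\sigma_b|\ge1-\eta$, and $0$ otherwise. This is a labeling, because the averaging squares of adjacent blocks share at least $4/9$ of their sites.

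The *width* of a cluster is the side, in blocks, of the smallest square containing it. A cluster of width $j$ has at least $j$ blocks. For $R\le L/(4\ell)$, erase the clusters of $s^1$ of width less than $R$, one at a time, as follows. The outer boundary of such a cluster is connected [23], so it carries a single sign. Give that sign to the cluster and to everything it encloses.

The result is a labeling $s^R\in\mathcal S_R$. Its clusters are those of width at least $R$, and the labels adjacent to them are unchanged. Put $B_R=\sum_x(1-s_x^R\sigma_x)$. Then $\Delta_{s^R}\le8\eta|s^R|+mB_R/\ell$, so
$$\log Z\ge|s^R|-\frac{mB_R}{\eta\ell}.$$

Insert this and (19) in (18). Fix $\eta$ so small that the resulting term $C\eta\ell\,\mathbb E|s|$ is absorbed by the left side, and then fix $\ell$. Constants may now depend on both. Using $m^2N\ge1$, we obtain, for $1\le R\le L/(4\ell)$,
$$\mathbb E|s^R|+m\,\mathbb E\sum_x(1-\sigma_x)\le CN\big(e^{-R}+m^2+m\theta\big)+Cm\,\mathbb EB_R.\tag{20}$$

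### 6.5 Conclusion

Only blocks whose averaging square contains both spin values contribute to $|s^1|$ or $B_1$. So (11) and (10) give
$$\mathbb E(|s^1|+B_1)\le C\varrho(H)\le C\theta N .$$
Since $B_j\le2N$, (20) gives $\mathbb E|s^j|\le CN(e^{-j}+m)$. Together with $|s^j|\le|s^1|$, this yields
$$\mathbb E|s^j|\le CN\big(\sqrt\theta\,e^{-j/2}+m\big).$$

Erasing a cluster of width $j$ changes at most $j^2$ labels. That cluster contributes at least $j$ to each of $|s^1|,\dots,|s^j|$. Therefore
$$\mathbb EB_R\le\mathbb EB_1+2\ell^2\sum_{j<R}\mathbb E|s^j|\le CN\big(\sqrt\theta+Rm\big).$$
Take $R=\lceil2\log(1/m)\rceil$ in (20), which is allowed for large $L$. With (12), we conclude that (14) implies
$$\delta(m)\le C\big(\sqrt\theta+m\log(1/m)\big).\tag{21}$$

It remains to remove the assumption $\delta(m)\le\eta$. Choose $m_0\le\ell^{-2}$, and then $\theta_0\le\ell^{-2}$, so that the right side of (21) is at most $\eta/2$ for $m\le m_0$. By (10), $\delta(m_0)\le C\theta/m_0$, which is at most $\eta$ after decreasing $\theta_0$.

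The function $\delta$ is continuous, and by (21) it takes no value in $(\eta/2,\eta]$ on $[1/L,m_0]$. So (14) and (21) hold on this whole interval. Finally, $\delta$ is nonincreasing, by concavity of the free energy in $m$. The case $m=1/L$ of (21) therefore proves Theorem 3. ∎
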